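\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\BC}{\mathbb C}
\newcommand{\BF}{\mathbb F}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\bG}{\mathbf G}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\av}{\operatorname{av}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\sq}{$\square$}

\title{On outer actions of $p$-adic groups on factors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section{Introduction}
Let $G$ be a locally compact group. Let $\alpha$ be a continuous action of $G$
on a von Neumann factor $M$. The action is {\em outer} if $\alpha_g$ is inner
only for $g=1$, and it is {\em strictly outer} if
$M'\cap (M\rtimes G)=\BC$. A strictly outer action is outer. The converse holds
for discrete groups but fails in general, see \cite{V2}. It is the stronger
condition, which is much harder to check, that is needed in the uniqueness
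theorems of T.~Masuda and R.~Tomatsu \cite{MT} and of T.~Nishihara \cite{N}, and
in the work of R.~Boutonnet and A.~Brothier on intermediate subfactors
\cite{BB}. So one would like to know when outerness suffices. A.~Marrakchi and
S.~Vaes proved that it does if $M$ is full, see \cite{MV}. Further, B.~Morando
proved that $M'\cap (M\rtimes G)$ always lies in the crossed product by the
subgroup of elements acting without spectral gap, see \cite{Mo}. These criteria
give no information for the hyperfinite II$_1$ factor $R$, all of whose
automorphisms are approximately inner.

In this paper we allow $M$ to be arbitrary and solve the problem for $p$-adic Lie
groups: {\em all outer actions of such a group on factors are strictly outer if
and only if its closed abelian normal subgroups are discrete} (see Theorem 4
below). The theorem also covers simple algebraic groups over local fields of
positive characteristic, and just infinite pro-$p$ groups. For example, if $k$ is
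a non-archimedean local field, then any action of $PSL_n(k)$ on a factor is
strictly outer or consists of inner automorphisms. A compact $p$-adic Lie group
has a unique outer action on $R$, up to conjugacy, precisely when its Lie algebra
is semisimple; for finite groups this uniqueness is a theorem of V.~Jones
\cite{J}. Some restriction on the group is necessary: we give an outer action of
a simple group of tree automorphisms on $R$ which is not strictly outer.

We also treat ergodic actions. The question whether a compact simple Lie group can
act ergodically on $R$ goes back to \cite{HLS}, and A.~Wassermann proved that
$SU(2)$ cannot, see \cite{W}. We answer the corresponding question for all pro-$p$
groups, and we classify the ergodic actions of compact $p$-adic Lie groups (see
Theorem 2 and its Corollary). Connected groups are not considered here.

The proofs use the notion of support in a crossed product, which comes from
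P.~Eymard \cite{E} and was applied to relative commutants in \cite{BB, Mo}. We show
that $M'\cap (M\rtimes G)$ is graded by a closed normal subgroup $S\subset G$. The
main new step is Theorem 1: if $S$ has a finitely generated open pro-$p$ subgroup,
then commutators of elements of $S$ act on $M$ by inner automorphisms.

\section{Recollections}
\subsection{Notations} All groups are second countable, von Neumann algebras have
separable preduals, and actions are continuous. The letter $G$ denotes a totally
disconnected locally compact group. Tensor products are von Neumann tensor
products, and the weak topology is the $\sigma$-weak one. We write $N^K$ for the
set of $K$-fixed elements of $N$. If $K$ is compact, $\av_K(x)$ is the average of
$x$ over $K$. Note that $\av_K(x)\to x$ weakly when $K$ shrinks to $\{1\}$.

The {\em right support} of a subset $X$ of a von Neumann algebra is the smallest
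projection $r$ such that $xr=x$ for all $x\in X$. It equals $1$ if and only if
$Xq=0$ implies $q=0$. The {\em left support} is defined similarly.

\subsection{Condition (F)} \label{F}
The {\em Frattini subgroup} $\Phi (U)$ of a profinite group $U$ is the
intersection of its maximal proper open subgroups. If $H$ is a closed subgroup and
$H\Phi (U)=U$, then $H=U$. If $L\subset \Phi (U)$ is open and normal in $U$, then
$\Phi (U/L)=\Phi (U)/L$. A pro-$p$ group is (topologically) finitely generated if
and only if its Frattini subgroup is open, see \cite{DDMS}, Chapter 1.

{\bf Definition.} {\em A locally compact group satisfies} (F) {\em if it has an
open subgroup $U$ which is a direct product of finitely many finitely generated
pro-$p$ groups (the prime $p$ may vary).}

For such $U$ all finite continuous quotients are nilpotent and $\Phi (U)$ is open.
An open subgroup of $U$ is a product of the same kind. Discrete groups satisfy
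(F). A $p$-adic Lie group satisfies (F) by Lazard's theorem, and its closed
subgroups are again $p$-adic Lie groups, see \cite{DDMS}, Chapters 8 and 9.

\subsection{Crossed products} \label{cp}
Let $G$ act on $M\subset B(\mathcal H)$. The crossed product $M\rtimes G$ acts on
$L^2(G,\mathcal H)$ and is generated by $M$ and the left translations $\lambda_g$.
For a closed subgroup $H$ the algebra generated by $M$ and $\lambda (H)$ is
$M\rtimes H$, and
$$
M\rtimes H=(M\rtimes G)\cap L^\infty (H\backslash G)', \eqno{(1)}
$$
see \cite{NT}, Theorem VII.1.1. This is true for any locally compact group.

For a compact open subset $C\subset G$ let $N(C)$ be the weakly closed span of the
elements $x\lambda_g$ with $x\in M$, $g\in C$. There is a normal $M$-bimodule
projection $E_C$ of $M\rtimes G$ onto $N(C)$ such that
$E_C(x\lambda_g)=1_C(g)x\lambda_g$, cf. \cite{BB}. Indeed, $C$ is a finite disjoint
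union of cosets $gK$ of a compact open subgroup $K$, and one can put
$$
E_{gK}(y)=\sum_{Kh\in K\backslash G}1_{gKh}\,y\,1_{Kh}.
$$
Clearly $E_CE_{C'}=E_{C\cap C'}$, and $E_C$ is additive with respect to disjoint
unions. The formula shows that $y=0$ if $E_C(y)=0$ for all $C$. An element lying
in $N(K)$ for all compact open subgroups $K$ commutes with $L^\infty (G)$. So (1)
gives
$$
\bigcap_K N(gK)=M\lambda_g. \eqno{(2)}
$$

\subsection{Some results on strictly outer actions} \label{known}
The following facts are needed only in the last two sections.

(a) An action of a compact group $G$ on a factor $M$ is strictly outer if and only
if it is {\em minimal}, that is, faithful with $(M^G)'\cap M=\BC$; see \cite{V1},
Proposition 6.2.

(b) Every locally compact group has a strictly outer action on $R$, see \cite{V2}.

(c) Any two minimal actions of a compact group on $R$ are conjugate, see
\cite{MT}.

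(d) Any two strictly outer actions on $R$ of an amenable group with a compact open
subgroup are cocycle conjugate, see \cite{N}, Theorem B.

\subsection{} \label{nilp}
Nilpotency will be used only through the following statement.

{\bf Lemma.} {\em Let a finite nilpotent group $F$ act on a unital $C^*$-algebra
$B$ by inner automorphisms. If $B^{\Phi (F)}$ lies in the center of $B$, then the
action is trivial.}

{\bf Proof.} Let $\pi$ be an irreducible representation of $B$. Its kernel is
$F$-invariant, so $F$ acts on $\pi (B)$, an algebra with trivial center. It is
enough to prove that this action is trivial. By averaging,
$\pi (B)^{\Phi (F)}=\pi (B^{\Phi (F)})=\BC$.

Suppose that the image of $F$ in $\Aut (\pi (B))$ is nontrivial. Being nilpotent,
it has a central element of prime order $\ell$. This element is $\Ad w$ for a
non-scalar unitary $w\in \pi (B)$. For $f\in F$ the unitary $f(w)$ implements the
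same automorphism as $w$, so $f(w)=\chi (f)w$ for a character $\chi$ of $F$. Since
$w^\ell$ is a scalar, $\chi^\ell =1$. Thus the kernel of $\chi$ has index $1$ or
$\ell$, and it contains $\Phi (F)$. Hence $w\in \pi (B)^{\Phi (F)}=\BC$, a
contradiction. \sq

\section{Relative commutant}
\subsection{Notations} \label{full}
We fix an action $\alpha$ of $G$ on a factor $M$ and put
$P=M'\cap (M\rtimes G)$. The group $G$ acts on $P$ by $\sigma_g=\Ad \lambda_g$. For
a compact open subset $C\subset G$ let $P(C)=P\cap N(C)=E_C(P)$. These are weakly
closed subspaces, increasing with $C$, and
$$
P(C)P(C')\subset P(CC'),\quad P(C)^*=P(C^{-1}),\quad
\sigma_g(P(C))=P(gCg^{-1}).
$$
If $C$ and $C'$ are disjoint, then $P(C\cup C')=P(C)\oplus P(C')$. By (2) the
intersection of the algebras $P(K)$ over all compact open subgroups $K$ is the
center of $M$, that is $\BC$.

{\bf Lemma.} {\em If $P(C)\ne 0$, then the left and right supports of $P(C)$ are
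equal to $1$.}

{\bf Proof.} For every sufficiently small compact open subgroup $K$ the set $C$ is
a finite union of cosets $gK$, and $P(C)$ is the sum of the spaces $P(gK)$. If
$x\in P(gK)$, then $x^*x\in P(K)$. So the right support of $P(C)$ lies in $P(K)$.
Since $K$ is arbitrarily small, this projection is a scalar. For the left support
pass to adjoints. \sq

\subsection{The support} \label{supp}
Let $S$ be the set of $g\in G$ such that $P(C)\ne 0$ for every compact open
neighborhood $C$ of $g$. We call it the {\em support} of $P$.

{\bf Proposition.} (a) {\em The set $S$ is a closed normal subgroup of $G$.}

(b) {\em The space $P(C)$ depends only on $C\cap S$, and it vanishes if and only if
$C\cap S=\emptyset$.}

(c) {\em If $S=\{1\}$, then $\alpha$ is strictly outer.}

{\bf Proof.} (a) It is clear that $S$ is closed, contains $1$, and is stable under
inversion and conjugation. Let $g,h\in S$ and $gh\in C$. Choose compact open
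neighborhoods $C_1$ of $g$ and $C_2$ of $h$ with $C_1C_2\subset C$. By Lemma
\ref{full} we have $0\ne P(C_1)P(C_2)\subset P(C)$. So $gh\in S$.

(b) If $C$ meets $S$, then $P(C)\ne 0$ by definition. Otherwise, by compactness,
$C$ is a finite disjoint union of compact open sets $C_i$ with $P(C_i)=0$, and so
$P(C)=0$. It follows that $P(C)=P(C\cap C')=P(C')$ whenever $C\cap S=C'\cap S$.

(c) Let $y\in P$ and let $K$ be a compact open subgroup. For every $C$ we have
$E_C(y-E_K(y))=E_{C\setminus K}(y)=0$ by (b). Hence $y\in P(K)$ for all $K$, and $y$
is a scalar. \sq

\subsection{Grading by $S$} \label{grad}
Let $D$ be a compact open subset of $S$. Then $DK\cap S=D$ for all small compact
open subgroups $K\subset G$. So we can define $P_D=P(C)$, where $C\subset G$ is any
compact open set with $C\cap S=D$. We write $P_D^L$ for $P_D\cap P^L$.

{\bf Proposition.} (a) {\em We have $P_DP_{D'}\subset P_{DD'}$,
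$P_D^*=P_{D^{-1}}$ and $\sigma_s(P_D)=P_{sDs^{-1}}$. If $D$ and $D'$ are disjoint,
then $P_{D\cup D'}=P_D\oplus P_{D'}$.}

(b) {\em If $D\ne \emptyset$, then the left and right supports of $P_D$ are equal
to $1$.}

(c) {\em Let $K$ be a compact open subgroup of $S$ and let $s\in S$. Then}
$$
xy=\sigma_s(y)x\quad \mbox{\em for all}\;\; x\in P_{sK},\; y\in P^K.
$$
{\em In particular, the algebras $P_K$ and $P^K$ commute.}

(d) {\em Let $s\in S$. If some nonzero element lies in $P_D$ for all compact open
neighborhoods $D$ of $s$ in $S$, then $\alpha_s$ is inner.}

{\bf Proof.} By compactness $DKD'K\cap S=DD'$ for all small compact open subgroups
$K\subset G$. Now (a) and (b) follow from \ref{full} and \ref{supp}.

(c) The compact group $K$ lies in a compact open subgroup $V$ of $G$. Let $L$ be an
open normal subgroup of $V$. Then $x\in P(sKL)$, so $\lambda_s^*x$ belongs to the
algebra generated by $M$ and $\lambda (KL)$. The element $\av_L(y)\in P$ is fixed
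by $KL$, so it commutes with this algebra. Thus
$x\av_L(y)=\sigma_s(\av_L(y))x$. Now let $L$ shrink to $\{1\}$.

(d) By (2) the given element is $a\lambda_s$ with $0\ne a\in M$. It commutes with
$M$, so $a\alpha_s(x)=xa$ for all $x\in M$. Then $a^*a$ and $aa^*$ are central, and
$a$ is a multiple of a unitary. \sq

\section{Commutators in the support}
In \ref{proj}--\ref{comm} we assume that $S$ satisfies (F). We fix an open subgroup
$U\subset S$ as in Definition \ref{F} and put $\Phi =\Phi (U)$. In these
subsections the letters $K$, $L$, $L'$ denote open normal subgroups of $U$
contained in $\Phi$.

\subsection{Projections $z_L$} \label{proj}
We begin with a variant of Kallman's decomposition of an automorphism into inner
and free parts \cite{K}. By Proposition \ref{grad} (c) the algebra $Z_L=P_L^L$ lies
in the center of $P^L$. Let $u\in U$, and let $e_L(u)$ be the right support of
$P_{uL}^L$.

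If $x\in P_{uL}^L$, then $x^*x$ and $xx^*$ lie in $Z_L$. So the left and right
supports of $x$ lie in $Z_L$; they commute with $x$, and therefore they coincide.
In particular $e_L(u)\in Z_L$. The partial isometry in the polar decomposition of
$x$ is the strong limit of $x(x^*x+\varepsilon )^{-1/2}$, so it lies in
$P_{uL}^L$. Adding up a maximal family of such partial isometries with orthogonal
supports, we get an element
$$
v_L(u)\in P_{uL}^L,\qquad v_L(u)^*v_L(u)=v_L(u)v_L(u)^*=e_L(u).
$$
The product $v_L(u)v_L(u')$ lies in $P_{uu'L}^L$ and has support $e_L(u)e_L(u')$.
Hence
$$
e_L(u)e_L(u')\le e_L(uu'). \eqno{(3)}
$$
Also $\sigma_t(e_L(u))=e_L(tut^{-1})$ for $t\in U$. Thus the projection
$$
z_L=\prod_{u\in U/L}e_L(u)
$$
belongs to $P_L^U$. Being fixed by $U$, it commutes with $P_U$.

{\bf Lemma.} {\em As $L$ decreases to $\{1\}$, the projections $z_L$ increase to
$1$.}

{\bf Proof.} Let $f_L(u)$ be the right support of $P_{u\Phi}^L$. The space
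$P_{u\Phi}$ is the direct sum of the $L$-invariant subspaces $P_{ukL}$,
$k\in \Phi /L$. Hence
$$
f_L(u)=\bigvee_{k\in \Phi /L}e_L(uk).
$$
As $L$ decreases, the spaces $P_{u\Phi}^L$ increase, and by averaging their union
is weakly dense in $P_{u\Phi}$. By Proposition \ref{grad} (b) the projections
$f_L(u)$ increase to $1$. Since $U/\Phi$ is finite, it remains to check that
$$
z_L=\prod_{u\in U/\Phi}f_L(u).
$$
The inequality $\le$ is clear. Let $\omega$ be a character of the commutative
$C^*$-algebra $Z_L$ which equals $1$ on the right hand side. By (3) the set of
$u\in U/L$ with $\omega (e_L(u))=1$ is closed under multiplication, and it meets
every coset of $\Phi /L$. So it is a subgroup of $U/L$ which, together with the
Frattini subgroup, generates $U/L$. Hence it is all of $U/L$, and
$\omega (z_L)=1$. \sq

\subsection{Action of $U$ on $P_Lz_L$} \label{triv}

{\bf Proposition.} {\em For every $L$ we have $P_Lz_L\subset P^U$.}

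{\bf Proof.} Let $L'\subset L$ and put $B=P_L^{L'}z_L$. This is a $U$-invariant von
Neumann algebra with unit $z_L$, on which $U$ acts through $U/L'$. The union of
these algebras over all $L'$ is weakly dense in $P_Lz_L$, so it is enough to show
that $U$ acts trivially on $B$.

Let $u\in U$, and put
$$
v=v_L(u)z_L,\qquad v'=v_{L'}(u)z_L.
$$
The projection $z_L$ commutes with $P_U$, and $z_L\le z_{L'}$ by Lemma \ref{proj}.
So $v$ and $v'$ are unitaries of $z_LPz_L$. Both lie in $P_{uL}^{L'}$. Hence
$w=v^*v'$ is a unitary of $B$.

We apply Proposition \ref{grad} (c) twice. Since $B\subset P^{L'}$ and
$v_{L'}(u)\in P_{uL'}$, we have $v'yv'^*=\sigma_u(y)$ for $y\in B$. Since
$B\subset P_L$ and $v\in P^L$, the element $v$ commutes with $B$. Therefore
$wyw^*=\sigma_u(y)$ for $y\in B$. So $U$ acts on $B$ by inner automorphisms.

Finally, $B^\Phi \subset P^L$ commutes with $B\subset P_L$. Thus Lemma \ref{nilp}
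applies to the action of $U/L'$ on $B$. \sq

\subsection{Inner commutators} \label{comm}

{\bf Theorem 1.} {\em Let $\alpha$ be an action of $G$ on a factor $M$, and assume
that the support $S$ of $M'\cap (M\rtimes G)$ satisfies} (F). {\em Then the
automorphism $\alpha_{sts^{-1}t^{-1}}$ is inner for all $s,t\in S$.}

\subsubsection{} \label{step}
We first extend Proposition \ref{triv}, in a weaker form, to elements outside $U$.

{\bf Lemma.} {\em For any $s\in S$ there exist $K$ and a nonzero $q\in P$ such that
$\sigma_s(w)q=wq$ for all $w\in P_K$.}

{\bf Proof.} If $L\subset sUs^{-1}$, then the coset $sU$ is stable under
conjugation by $L$. Averaging a nonzero element of $P_{sU}$ over a sufficiently
small $L$, we get a nonzero $x\in P_{sU}^L$. By Lemma \ref{proj} there is
$K\subset L$ such that $q=z_Kx\ne 0$.

Let $y\in P_Kz_K$. By Proposition \ref{triv} we have $y\in P^U$, so
$xy=\sigma_s(y)x$. On the other hand $y\in P_K$ and $x\in P^K$, so $xy=yx$. Thus
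$\sigma_s(y)x=yx$. We use this for $y=z_K$ and for $y=wz_K$, and obtain
$$
\sigma_s(w)q=\sigma_s(w)\sigma_s(z_K)x=\sigma_s(wz_K)x=wz_Kx=wq.
$$
The Lemma is proved. \sq

\subsubsection{Proof of Theorem 1}
Choose $K$ and $q$ for the element $s$ as in Lemma \ref{step}. Let $L\subset K$.
Take a maximal family of nonzero partial isometries $y_i\in P_{tL}$ with mutually
orthogonal range projections, and put $e=\sum_iy_iy_i^*$. Then
$e\in P_{tLt^{-1}}$, so $(1-e)P_{tL}\subset P_{tL}$. If this space contained a
nonzero element, its polar decomposition would enlarge the family. So
$(1-e)P_{tL}=0$, and $e=1$ by Proposition \ref{grad} (b).

The rows $(y_i)$ and $(\sigma_s(y_i))$ are coisometries. Hence the series
$$
c_L=\sum_i\sigma_s(y_i)y_i^*
$$
converges strongly to an element of norm at most $1$. By Proposition \ref{grad} (a)
it lies in $P_{D(L)}$, where $D(L)=stLs^{-1}Lt^{-1}$.

Let $y\in P_{tK}$. Then $y_i^*y\in P_K$, and Lemma \ref{step} gives
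$$
c_Lyq=\sum_i\sigma_s(y_i)(y_i^*y)q=\sum_i\sigma_s(y_i)\sigma_s(y_i^*y)q
=\sigma_s(y)q.
$$
The right hand side does not depend on $L$. It is nonzero for some $y$, because
$\sigma_s(P_{tK})$ has right support $1$ and $q\ne 0$. Therefore a weak cluster
point $c$ of the elements $c_L$, as $L$ decreases to $\{1\}$, is nonzero. The sets
$D(L)$ shrink to the point $sts^{-1}t^{-1}$, so $c\in P_D$ for every compact open
neighborhood $D$ of this point in $S$. Now Proposition \ref{grad} (d) completes the
proof. \sq

\subsection{Ergodic actions} \label{erg}
An action of $G$ on $M$ is {\em ergodic} if $M^G=\BC$. For such actions a similar
argument can be carried out directly in $M$.

{\bf Theorem 2.} {\em Let $G$ be a compact group satisfying} (F). {\em If $G$ acts
ergodically on a factor $M$, then $M$ is finite dimensional.}

{\bf Proof.} Let $H$ be an open normal subgroup of $G$. For a nonzero projection
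$e\in M^H$ the scalar $\av_G(e)$ dominates $[G:H]^{-1}e$, so it is at least
$[G:H]^{-1}$. Thus $M^H$ contains at most $[G:H]$ nonzero orthogonal projections,
and it is finite dimensional. It follows that the fixed point algebra of any open
subgroup is finite dimensional.

Choose an open subgroup $U\subset G$ as in Definition \ref{F}, put
$\Phi =\Phi (U)$, and let $L\subset \Phi$ run over open normal subgroups of $U$.
The finite dimensional algebras $M^\Phi \cap (M^L)'$ decrease with $L$, and their
intersection is central in $M$. So they are equal to $\BC$ for all small $L$. For
such $L$ the group $\Phi$ is transitive on the minimal central projections of
$M^L$. The stabilizer in $U$ of one of these projections generates $U$ together
with $\Phi$, so it equals $U$. Hence there is only one such projection, and $M^L$
is a matrix algebra.

Fix such an $L$ and let $L'\subset L$. Then $M^{L'}=M^L\otimes B$, where
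$B=(M^L)'\cap M^{L'}$ is a $U$-invariant matrix algebra. Moreover
$B^\Phi \subset M^L\cap (M^L)'=\BC$. By Lemma \ref{nilp} the group $U$ acts
trivially on $B$, so $B=\BC$. Thus $M^{L'}=M^L$ for all $L'$, and $M=M^L$. \sq

{\bf Corollary.} (a) {\em A pro-$p$ group admits an ergodic action on $R$ if and
only if it is not finitely generated.}

(b) {\em Any ergodic action of a compact $p$-adic Lie group on a von Neumann
algebra is induced from the action of a closed subgroup $H$ on $\End (V)$, where
$V$ is a finite dimensional irreducible projective representation of $H$.}

{\bf Proof.} (a) One implication is Theorem 2. If $G$ is not finitely generated,
then $G/\Phi (G)$ is a countably infinite product of copies of $(\BZ /p)^2$. The
group $(\BZ /p)^2$ acts ergodically on $M_p(\BC )$ by conjugation with the clock
and shift matrices. Take the infinite tensor product of these actions.

(b) The group $G$ acts ergodically on the center, which is therefore
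$L^\infty (G/H)$ for a closed subgroup $H$. By the imprimitivity theorem
(\cite{Ta}, X.4) the action is induced from an action of $H$ on a von Neumann
algebra $M_0$. Comparing centers and fixed points, we see that $M_0$ is a factor
and that $H$ acts ergodically. Since $H$ satisfies (F), Theorem 2 applies. \sq

\section{Abelian normal subgroups}
In this section $A$ is a non-discrete closed abelian normal subgroup of $G$.
Condition (F) is not assumed.

\subsection{The algebra $Q$} \label{Q}
Let $\Gamma$ be the dual group of $A$. It is not compact. The group $G$ acts on
$\Gamma$, and the subgroup $A\subset G$ acts trivially. The affine action of
$\Gamma \rtimes G$ on $\Gamma$ gives, after normalization by the modulus, an
orthogonal representation on the real Hilbert space $L^2(\Gamma )$. Let
$(X,\mu )$ be the corresponding Gaussian probability space, with its measure
preserving action of $\Gamma \rtimes G$, see \cite{BHV}, A.7. Then
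$L^\infty (X)$ is infinite dimensional and $A$ acts trivially on it. The
representation of $\Gamma$ on $L^2(X)\ominus \BC$ is the sum of the positive
symmetric powers of the regular representation, so its coefficients vanish at
infinity. Hence {\em every eigenfunction of $\Gamma$ on $X$ is constant}.

Put $Q=L^\infty (X)\rtimes \Gamma$, with canonical unitaries $u_\chi$,
$\chi \in \Gamma$. Let $\theta$ be the dual action of $A$, so that
$\theta_a(u_\chi )=\chi (a)u_\chi$ and $Q^\theta =L^\infty (X)$. The action of $G$
on $X$ extends to an action $\rho$ on $Q$ with $\rho_g(u_\chi )=u_{g\chi}$. We have
$$
\rho_g\theta_a\rho_g^{-1}=\theta_{gag^{-1}},\qquad \rho_a=\id \qquad
(g\in G,\; a\in A).
$$

\subsection{The action $\gamma$} \label{gamma}
Choose a strictly outer action $\beta$ of $G$ on $R$, see \ref{known} (b). Let
$$
M=(R\otimes Q)\rtimes_{\beta \otimes \theta}A,
$$
with canonical unitaries $w_a$, $a\in A$. The group $G$ acts on $M$ by
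$$
\gamma_g|_{R\otimes Q}=\beta_g\otimes \rho_g,\qquad \gamma_g(w_a)=w_{gag^{-1}}.
$$

{\bf Lemma.} {\em Let $g\in G$, and let $v\in M$ be a nonzero element such that
$vx=\beta_g(x)v$ for all $x\in R$. Then $g\in A$ and $v\in w_gQ$.}

{\bf Proof.} Using the diagonal subgroup of $A\times A$, we consider the inclusions
$$
M\subset (R\rtimes A)\otimes (Q\rtimes_\theta A)\subset
(R\rtimes G)\otimes (Q\rtimes_\theta A),\qquad w_a=\lambda_a\otimes \lambda_a.
$$
The element $(\lambda_g^*\otimes 1)v$ commutes with $R\otimes 1$. Since $\beta$ is
strictly outer, $v=\lambda_g\otimes y$ for some nonzero $y\in Q\rtimes_\theta A$.
So $\lambda_g\in R\rtimes A$, and $g\in A$ by (1). Thus $w_g^*v=1\otimes y'$ with
$y'\in Q\rtimes_\theta A$.

The dual actions of $\Gamma$ on the first and on the second tensor factor agree on
$M$. The first one fixes $1\otimes y'$, hence so does the second one. This means
that $y'\in Q$. \sq

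\subsection{} \label{constr}
We can now check that $\gamma$ has the required properties.

{\bf Theorem 3.} {\em If $G$ has a non-discrete closed abelian normal subgroup,
then $G$ has an outer action on a factor which is not strictly outer. If $G$ is
compact, this factor can be taken to be $R$.}

{\bf Proof.} By Lemma \ref{gamma} a central element of $M$ lies in $Q$. It commutes
with all $w_a$, so it lies in $L^\infty (X)$. It commutes with all $u_\chi$, so it
is constant. Thus $M$ is a factor.

Suppose that $\gamma_g=\Ad v$ for a unitary $v\in M$. By Lemma \ref{gamma} we have
$g=a\in A$ and $v=w_ay$ with $y\in Q$. The automorphism $\gamma_a$ fixes all
$w_b$, so $y$ commutes with them and $y\in L^\infty (X)$. It also fixes $Q$
pointwise, so $\Ad y=\theta_a^{-1}$ on $Q$. This gives
$u_\chi yu_\chi^*=\chi (a)y$ for all $\chi \in \Gamma$. By \ref{Q} the function $y$
is constant, and then $a=1$. Thus $\gamma$ is outer.

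For $b\in A$ let $\gamma'_b$ be the automorphism of $M$ which equals
$\id \otimes \theta_b^{-1}$ on $R\otimes Q$ and fixes all $w_a$. Then
$\gamma_b=\Ad w_b\circ \gamma'_b$, and $w$ is a cocycle for $\gamma'$. Therefore
$$
M\rtimes_\gamma A\cong M\rtimes_{\gamma'}A\cong (R\otimes Q)\rtimes (A\times A),
$$
where $(a,b)$ acts by $\beta_a\otimes \theta_{ab^{-1}}$. In the coordinates
$(a,ab^{-1})$ the last algebra is $(R\rtimes A)\otimes (Q\rtimes_\theta A)$. By
Takesaki duality (\cite{Ta}, X.2) we have
$Q\rtimes_\theta A\cong L^\infty (X)\otimes B(L^2(\Gamma ))$. So
$M\rtimes_\gamma A$ has a nontrivial center. This center is contained in
$M'\cap (M\rtimes_\gamma G)$, and $\gamma$ is not strictly outer.

Now let $G$ be compact. Then $\Gamma$ is a countable abelian group, so $Q$ is
finite and injective. The projection $e=\int_Aw_a\,da$ is $G$-invariant, and $eMe$
is isomorphic to the fixed point algebra of $\beta \otimes \theta$ in
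$R\otimes Q$. So $eMe$ is a finite injective factor containing $L^\infty (X)$, and
it is isomorphic to $R$ by Connes' theorem \cite{C}. The action of $G$ on $eMe$ is
outer, because an automorphism of a factor which is inner on a nonzero invariant
corner is inner. Since $M$ is a factor, $e$ has central support $1$ in
$M\rtimes A$. Hence $(eMe)\rtimes A=e(M\rtimes A)e$ has a nontrivial center as
well. \sq

\section{Strict outerness}
\subsection{The criterion} \label{main}
Theorems 1 and 3 combine to give the main result.

{\bf Theorem 4.} {\em Assume that every closed normal subgroup of $G$ satisfies}
(F); {\em this holds for any $p$-adic Lie group. Then the following conditions are
equivalent:}

(i) {\em every outer action of $G$ on a factor is strictly outer;}

(ii) {\em every closed abelian normal subgroup of $G$ is discrete.}

{\bf Proof.} By Theorem 3, (i) implies (ii). Assume (ii), and let $\alpha$ be an
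outer action. The support $S$ is a closed normal subgroup, so it satisfies (F). By
Theorem 1 and outerness, all commutators in $S$ are trivial. Thus $S$ is abelian,
and by (ii) it is discrete. For $s\in S$ the space $P_{\{s\}}$ is now defined and
nonzero, so $\alpha_s$ is inner by Proposition \ref{grad} (d). Hence $S=\{1\}$, and
$\alpha$ is strictly outer by Proposition \ref{supp} (c). \sq

{\bf Corollary.} {\em Let $G$ be as in Theorem} 4.

(a) {\em If $G$ is compact, then its outer actions on $R$ form a single conjugacy
class if and only if $G$ has no infinite closed abelian normal subgroup.}

(b) {\em If $G$ is amenable and satisfies} (ii), {\em then any two outer actions of
$G$ on $R$ are cocycle conjugate.}

(c) {\em If $G$ is simple as an abstract group, then any action of $G$ on a factor
is strictly outer or consists of inner automorphisms.}

{\bf Proof.} Part (a) follows from Theorems 3 and 4 and from \ref{known} (a), (b),
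(c). Part (b) follows from Theorem 4 and \ref{known} (d). In (c) condition (ii)
holds. The elements acting by inner automorphisms form a normal subgroup, so either
all elements act in this way, or the action is outer and Theorem 4 applies. \sq

\subsection{Examples} Theorem 4 applies in cases (a)--(c) below, while (d) shows
that its hypothesis cannot be omitted.

(a) Let $G$ be a $p$-adic Lie group with semisimple Lie algebra $\mathfrak g$. The
Lie algebra of a closed abelian normal subgroup is an abelian ideal, so it is zero
and (ii) holds. For compact $G$ the converse is true. Indeed, if $\mathfrak g$ is
not semisimple, it has a nonzero $G$-invariant abelian ideal, and the exponential
of a small $G$-invariant lattice in this ideal is an infinite closed abelian normal
subgroup. Thus a compact $p$-adic Lie group has a unique outer action on $R$, up to
conjugacy, if and only if $\mathfrak g$ is semisimple. This is the case for
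$SL_n(\BZ_p)$.

(b) Let $k$ be a non-archimedean local field of any characteristic, and let $\bG$
be a simply connected, absolutely almost simple, isotropic algebraic group over
$k$. Let $G$ be the quotient of $\bG (k)$ by its center, for instance
$G=PSL_n(k)$. This group is simple, see \cite{T1, PR}. By a theorem of C.~Riehm
\cite{Ri}, a non-central closed normal subgroup of a compact open subgroup of
$\bG (k)$ is open. So an open pro-$p$ subgroup of $\bG (k)$ has an open Frattini
subgroup, and $G$ satisfies (F). Hence Corollary \ref{main} (c) applies to $G$.

(c) Let $G$ be a just infinite pro-$p$ group, that is, an infinite pro-$p$ group
whose nontrivial closed normal subgroups are open. Then $G$ and its closed normal
subgroups are finitely generated. So $G$ has a unique outer action on $R$, up to
conjugacy, if and only if it is not virtually abelian. The Nottingham group over
$\BF_p$, $p>2$, is an example, see \cite{Ca}. For such groups Theorem 1 says more:
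any action on a factor is either minimal or inner on an open subgroup. Indeed, if
$S\ne \{1\}$, then $S$ is open. Its commutator subgroup is closed (\cite{DDMS},
Proposition 1.19), nontrivial and normal in $G$, and therefore it is open.

(d) Let $T$ be the $4$-regular tree, and let $G\subset \Aut (T)$ be the subgroup of
index two preserving the bipartition. This group is simple, see \cite{T2}. For a
vertex $v$ let $\Pi_v$ be the set of the three partitions of the edges at $v$ into
two pairs. Let $V_v$ be the two dimensional space of functions on $\Pi_v$ with sum
zero. The action of $G$ on the union of the sets $\Pi_v$ defines an action $\alpha$
on the tracial tensor product
$$
\bigotimes_v\End (V_v)\cong R.
$$
This action is outer. Indeed, an element $g\ne 1$ moves infinitely many vertices
$v_n$. Unitaries $x_n\in \End (V_{v_n})$ of trace zero form a central sequence, and
$\|\alpha_g(x_n)-x_n\|_2=\sqrt 2$.

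Fix a vertex $o$. Let $U_n$ be the pointwise stabilizer of the ball of radius $n$
around $o$, and let $R_n$ be the tensor product over this ball, with $R_{-1}=\BC$.
The group $U_n$ acts trivially on $R_{n-1}$. At the vertices $v$ at distance $n$
from $o$ it induces the full product of the symmetric groups of the sets $\Pi_v$,
which is irreducible on the tensor product of the corresponding spaces $V_v$. So
$R_n^{U_n}=R_{n-1}$, and by induction $R_n^{U_0}=\BC$ for all $n$. Thus the compact
open subgroup $U_0$ acts ergodically on $R$. By \ref{known} (a) its action is not
strictly outer, and so neither is $\alpha$. In particular, condition (F) cannot be
dropped from Theorem 2 or from Theorem 4, even for simple groups in the latter case.

\end{document}
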